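# The barrier parameter of the $\ell_p$ ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bubeck, Cohen, Lee and Li (2018) conjectured that for $p>2$ every self-concordant barrier for the unit ball of $\ell_p^n$ has parameter at least $n/\mathrm{polylog}(n)$. They proved this for sign-symmetric barriers. We prove the conjecture with no logarithmic loss, and we determine the optimal parameter up to absolute constants for all $n$ and $p$: it is of order $1+\delta^3n$, where $\delta=|1/2-1/p|$. If the ball may be replaced by any convex body within a factor $D$ of it, the optimal order is $1+\delta^3nD^{-1/\delta}$. As a consequence, the $\ell_p^n$ ball has semidefinite extension complexity $\Theta_p(n)$ for every rational $p\neq2$.

## 1. Introduction

Call a $C^3$ function $F$ on an open convex set *self-concordant* if its Hessian is positive definite, it tends to $+\infty$ at every boundary point, and
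$$|\nabla^3F(x)[h,h,h]|\le 2\,(\nabla^2F(x)[h,h])^{3/2}.$$
Let $K$ be a closed convex set with nonempty interior that contains no line. A *$\nu$-barrier* for $K$ is a self-concordant function on $\operatorname{int}K$ with $\langle\nabla F(x),h\rangle^2\le\nu\,\nabla^2F(x)[h,h]$. For such $K$, positive definiteness follows from convexity and the other conditions, so it is no restriction. Let $\nu(K)$ be the infimum of the possible $\nu$. A $\nu$-barrier gives an interior-point method with $O(\sqrt\nu\log(1/\epsilon))$ iterations [8].

Let $B_p^n$ be the unit ball of $\ell_p^n$, and let $\mathcal P_p^n=\{(x,t):\|x\|_p\le t\}$ be the $p$-norm cone. Throughout,
$$\frac1p+\frac1q=1,\qquad \delta=\Big|\frac12-\frac1p\Big|,$$
and logarithms are natural.

### Previous results

It is classical that $\nu(B_2^n)=1$ and $\nu(B_\infty^n)=n$ [8]. Every convex body in $\mathbb R^n$ has an $n$-barrier (Lee and Yue [6]), and $\mathcal P_p^n$ has a logarithmically homogeneous barrier with parameter $n+1$ (Hildebrand [4]). For intermediate $p$, the known lower bounds are as follows.

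* For $p>2$, Bubeck, Cohen, Lee and Li [2, Theorem 3] proved
$$\nu\ge \frac{n}{(O(p)\log n)^{p/(p-2)}}$$
for barriers satisfying $F(x_1,\dots,x_n)=F(|x_1|,\dots,|x_n|)$. **They conjectured that the symmetry assumption can be removed.** One cannot simply average over signs, because averaging does not preserve self-concordance.
* For arbitrary barriers, they proved $\nu=\Omega(n^{1-2/p})$ and $\nu\ge n^{1/p}/(O(p)\log n)^{p/(p-2)}$. For $p=3$ this gives $\Omega(n^{1/3})$.
* Pirau and Hildebrand [9], building on [10] and improving on [3], proved
$$\nu\ge\max\Big\{\frac3{1+\min(1/p,1/q)},\ 1+n^{\delta}\Big\}$$
for logarithmically homogeneous barriers on $\mathcal P_p^n$. Their December 2026 comparison of known bounds [9, §4.3] still lists the near-linear bound only for symmetric barriers.

Thus, for every fixed $p\in(1,\infty)\setminus\{2\}$, the upper and lower bounds differed by a power of $n$.

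### New results

For $D\ge1$, call a convex body $K$ a *$D$-approximation* of $B_p^n$ if $D^{-1}B_p^n\subseteq K\subseteq B_p^n$. No symmetry of $K$ is assumed. Let $\nu_D(p,n)$ be the infimum of $\nu(K)$ over all $D$-approximations. In particular, $\nu_1(p,n)=\nu(B_p^n)$.

**Theorem 1.** *There are absolute constants $c,C>0$ such that for all $n\ge1$, $p\in[1,\infty]\setminus\{2\}$ and $D\ge1$,*
$$c\,\big(1+\delta^3nD^{-1/\delta}\big)\ \le\ \nu_D(p,n)\ \le\ C\,\big(1+\delta^3nD^{-1/\delta}\big).$$
*For $p>2$ we have the explicit bound*
$$\nu_D(p,n)\ \ge\ \tfrac1{400}\,\delta^3nD^{-1/\delta}.\tag{1}$$
*The optimal parameter of a logarithmically homogeneous barrier for $\mathcal P_p^n$ is also of order $1+\delta^3n$, and it is at least $\delta^3n/400$.*

The case $D=1$ of (1) proves the conjecture of [2]. It also removes the logarithmic loss, which is new even for symmetric barriers. The upper bound requires a new barrier for $p$ near $2$. Together, the two bounds show that $\nu(B_p^n)$ stays bounded as $n\to\infty$ exactly when $|p-2|=O(n^{-1/3})$.

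For large $p$ we also obtain the sharp leading constant, uniformly in $n$.

**Theorem 2.** *For all $n\geq 1$ and $2<p<\infty$,*
$$\Big(1-7\sqrt{\tfrac{\log p}{p}}\Big)\,n\ \le\ \nu(B_p^n)\ \le\ n.$$

A *lift* of $K$ over a cone $\mathcal C$ is a representation $K=P(\mathcal C\cap\mathcal L)$, with $\mathcal L$ an affine subspace and $P$ linear. The *semidefinite extension complexity* $\operatorname{sxc}(K)$ is the least $r$ such that $K$ has a lift over the cone of positive semidefinite $r\times r$ matrices.

Li and Shu [7] proved that $\operatorname{sxc}(B_2^n)=\lceil2\sqrt{n-1}\rceil$ for $n\geq 2$. They obtained the same lower bound for rational $p\in(1,\infty)$ and remarked that it is unlikely to be tight. We determine the correct order.

**Corollary 3.** *Fix a rational $p\ge1$ with $p\ne2$.*

1. *$\operatorname{sxc}(B_p^n)=\Theta_p(n)$.*
2. *The least $N$ such that some $D$-approximation of $B_p^n$ has a lift over a product of $N$ second-order cones, of arbitrary dimensions, is $\Theta_p(1+nD^{-1/\delta})$.*

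*The lower bounds also hold for irrational $p$.*

### Method and credit

Our lower bound resembles the argument by which Zhang, Fu and Dai [10] found the optimal parameter of the three-dimensional power cone. They compare two rates. Self-concordance limits how fast a second derivative of an arbitrary barrier can drift from one scale to another, while a power-law boundary forces it to drift.

In three dimensions such a comparison cannot give a bound above $3$. We make a similar one for the conjugate barrier, along all $n$ coordinate directions. We then add the $n$ contributions by a Lindeberg interpolation between a dense and a sparse random vector with the same covariance. This step replaces the symmetry assumption.

Random sign vectors already appear in [2], and so does the idea of smoothing the power function near zero, which we use for the upper bound. Koehler and Sohn [5] used self-concordant barriers in a Lindeberg argument to prove a universality theorem. We argue in the opposite direction: the $\ell_q$ norm distinguishes our two random vectors, so the barrier parameter must be large.

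## 2. Standard facts

We use the following facts from [8, §§2.3, 2.4, 5.1].

**(F1)** Adding barriers gives a barrier for the intersection, and the parameters add. Restriction to an affine subspace that meets the interior preserves the parameter. A $\nu$-barrier for $K$ has $\nu\ge1$ and satisfies
$$\langle\nabla F(x),y-x\rangle\le\nu\qquad(x\in\operatorname{int}K,\ y\in K).$$

**(F2)** If $F$ is self-concordant, then its conjugate $F^*(\theta)=\sup_x\{\langle\theta,x\rangle-F(x)\}$ is finite exactly on the open set $\nabla F(\operatorname{dom}F)$, and it is self-concordant there. The maps $\nabla F$ and $\nabla F^*$ are mutually inverse, and so are the Hessians at corresponding points.

**(F3)** If a convex body $K$ is an affine image of a convex body $Q$, then $\nu(K)\le\nu(Q)$. The barrier is obtained by partial minimization.

**(F4)** A logarithmically homogeneous barrier with parameter $\nu$ on a regular cone is a self-concordant function with $F(tx)=F(x)-\nu\log t$. It is a $\nu$-barrier, and the dual cone has such a barrier with the same parameter [8, Theorem 2.4.4]. If a convex body $K$ has a $\nu$-barrier, then the cone over $K$ has a logarithmically homogeneous barrier with parameter at most $C_0\nu$, where $C_0$ is absolute [8, Proposition 5.1.4].

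The dual of the cone over $K$ is the cone over $-K^\circ$, where $K^\circ$ is the polar body. So (F1) and (F4) give
$$\nu(K^\circ)\le C_0\,\nu(K)\qquad\text{whenever }0\in\operatorname{int}K.\tag{2}$$

Finally, if $g$ is self-concordant on $\mathbb R$, then
$$u\mapsto g''(u)^{-1/2}\ \text{ is 1-Lipschitz},\tag{3}$$
because its derivative is $-\frac12g'''/(g'')^{3/2}$.

## 3. The lower bound

In this section $2<p\le\infty$, so $\delta=\frac12-\frac1p=\frac1q-\frac12$. Let $F$ be a $\nu$-barrier for a $D$-approximation $K$ of $B_p^n$, and put $\Psi=F^*$.

Since $K$ is bounded, $\Psi$ is finite and self-concordant on all of $\mathbb R^n$. Its gradient takes values in $K$, so
$$\|\nabla\Psi(\theta)\|_p\le1.\tag{4}$$
Apply (F1) at $x=\nabla\Psi(\theta)$ and maximize over $y\in D^{-1}B_p^n$. Together with (4), this gives
$$D^{-1}\|\theta\|_q-\nu\ \le\ \langle\theta,\nabla\Psi(\theta)\rangle\ \le\ \|\theta\|_q.\tag{5}$$
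Apply (5) at $s\theta$, divide by $s$, and integrate over $s\in[\frac14,1]$:
$$\tfrac34D^{-1}\|\theta\|_q-\nu\log4\ \le\ \Psi(\theta)-\Psi(\theta/4)\ \le\ \tfrac34\|\theta\|_q.\tag{6}$$

### 3.1. Drift of the second derivative along a line

**Lemma 4.** *Let $g$ be self-concordant on $\mathbb R$. Put*
$$y=\frac{g'(1)-g'(-1)}2,\qquad S_g(a)=\frac{g(a)+g(-a)-2g(0)}{a^2}.$$
*Then $|S_g(1)-S_g(a)|\le2y^{3/2}+4y^2$ for all $0<a\le1$.*

*Proof.* Let $M=g''(u_0)$ be the maximum of $g''$ on $[-1,1]$. By (3),
$$g''(u)\ge(M^{-1/2}+|u-u_0|)^{-2}.$$
The right side decreases in $|u-u_0|$, so its integral over $[-1,1]$ is smallest when $u_0$ is an endpoint. Hence
$$2y=\int_{-1}^1g''\ \ge\ \int_0^2\frac{du}{(M^{-1/2}+u)^2}=\frac{2M}{1+2\sqrt M}.$$
Thus $M\le y+2y\sqrt M$, and so
$$\sqrt M\le y+\sqrt{y^2+y}\le\sqrt y+2y.$$

On $[-1,1]$ we have $|g'''|\le2\sqrt M\,g''$. Therefore, for $0\le u\le1$,
$$|g''(u)-g''(au)|+|g''(-u)-g''(-au)|\le\int_{-1}^1|g'''|\le4y\sqrt M.$$
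Taylor's formula gives
$$S_g(a)=\int_0^1(1-u)\big(g''(au)+g''(-au)\big)\,du.$$
It follows that $|S_g(1)-S_g(a)|\le2y\sqrt M\le2y^{3/2}+4y^2$. ∎

### 3.2. Summing over the coordinates

Fix $\rho\in(0,1)$ and put $k=\rho n$. The number $k$ need not be an integer and may be less than $1$. Define two probability measures with mean $0$ and variance $\rho$:

* $\mu_0$ is uniform on $\{-\sqrt\rho,\sqrt\rho\}$;
* $\mu_1$ has mass $\rho/2$ at each of $\pm1$ and mass $1-\rho$ at $0$.

For $0\le t\le1$, let $X_t\in\mathbb R^n$ have independent coordinates with law $(1-t)\mu_0+t\mu_1$.

**Lemma 5.** *For $b>0$ and $Y=bk^{-1/p}$,*
$$\big|\mathbb E\Psi(bX_1)-\mathbb E\Psi(bX_0)\big|\le k\Big(4Y^{3/2}+\frac{Y^2}\delta\Big).$$

*Proof.* The function $f(t)=\mathbb E\Psi(bX_t)$ is a polynomial. Fix $t\in(0,1)$. Let $X_t^{(i)}$ be $X_t$ with its $i$th coordinate set to zero, and define
$$g_i(u)=\Psi\big(b(X_t^{(i)}+ue_i)\big),\qquad y_i=\frac{g_i'(1)-g_i'(-1)}2>0.$$
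The random function $g_i$ is self-concordant and is independent of the $i$th coordinate of $X_t$. Differentiating the product measure gives
$$f'(t)=\sum_{i=1}^n\mathbb E\Big[\int g_i\,d\mu_1-\int g_i\,d\mu_0\Big]
=\frac\rho2\sum_{i=1}^n\mathbb E\big[S_{g_i}(1)-S_{g_i}(\sqrt\rho)\big].$$
By Lemma 4,
$$|f'(t)|\le k\cdot\frac1n\sum_{i=1}^n\mathbb E\big[y_i^{3/2}+2y_i^2\big].\tag{7}$$

Suppose first that $p<\infty$. The $i$th coordinate of $X_t$ takes each of the values $\pm1$ with probability $t\rho/2$. By (4), independence, and convexity of $|\cdot|^p$,
$$b^p\ \ge\ \sum_i\mathbb E\,|b\,\partial_i\Psi(bX_t)|^p
\ \ge\ \frac{t\rho}2\sum_i\mathbb E\big[|g_i'(1)|^p+|g_i'(-1)|^p\big]
\ \ge\ t\rho\sum_i\mathbb Ey_i^p.$$
So $\frac1n\sum_i\mathbb Ey_i^p\le Y^p/t$. Since $p>2$, Jensen's inequality gives
$$\frac1n\sum_i\mathbb Ey_i^r\le Y^rt^{-r/p}\qquad\text{for }r\in\{3/2,\,2\}.\tag{8}$$
If $p=\infty$, then (4) gives $y_i\le b=Y$, so (8) holds in this case too.

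Insert (8) into (7) and integrate over $t$, using
$$\int_0^1t^{-3/(2p)}\,dt\le4,\qquad\int_0^1t^{-2/p}\,dt=\frac1{2\delta}.$$
This gives the stated bound. ∎

### 3.3. Proof of (1)

Choose $\rho=e^{-3}D^{-1/\delta}$, and choose $b$ so that $Y=\delta^2/9$. Note that $bk^{1/q}=kY$.

For the dense vector,
$$D^{-1}\|bX_0\|_q=D^{-1}b\,\rho^{1/2}n^{1/q}=D^{-1}\rho^{-\delta}kY=e^{3\delta}kY\ge(1+3\delta)kY.$$
For the sparse vector,
$$\mathbb E\|bX_1\|_q\le b\,(\mathbb E\|X_1\|_q^q)^{1/q}=kY.$$

Put
$$\Delta=\mathbb E\big[\Psi(bX_0)-\Psi(bX_0/4)\big]-\mathbb E\big[\Psi(bX_1)-\Psi(bX_1/4)\big].$$
By (6),
$$\Delta\ge\tfrac94\,\delta kY-\nu\log4.$$
By Lemma 5, applied with $b$ and with $b/4$,
$$\Delta\le k\Big(\frac92Y^{3/2}+\frac{17}{16}\frac{Y^2}\delta\Big).$$
Substituting $Y=\delta^2/9$, we obtain
$$\nu\log4\ \ge\ k\delta^3\Big(\frac14-\frac16-\frac{17}{1296}\Big)=\frac{91}{1296}\,e^{-3}\,\delta^3nD^{-1/\delta}.$$
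Since $91/(1296\,e^3\log4)=0.00252\ldots>1/400$, this proves (1). ∎

## 4. A matching barrier

Let $E=E_1\times\dots\times E_k$ be a product of Euclidean spaces, with norms written $|\cdot|$. Define
$$K=\big\{x\in E:\ (|x_1|,\dots,|x_k|)\in B_p^k\big\}.$$

**Proposition 6.** *For $2<p\le\infty$, we have $\nu(K)\le676\,(1+3k\delta^3)$.*

The case $p\ge3$ is easy. The body $K$ is a projection of
$$\{(x,z):\ |x_i|\le z_i\text{ for all }i,\ z\in B_p^k\}.$$
Adding $-\sum_i\log(z_i^2-|x_i|^2)$ to a $k$-barrier for $B_p^k$ gives a $3k$-barrier for this set. By (F3) and $\delta\ge1/6$, we get $\nu(K)\le3k\le648\,k\delta^3$.

For the rest of this section assume $2<p\le3$, so that $3/2\le q<2$. We construct the conjugate of the barrier. Put
$$\eta=\delta^{2/q},\qquad A=1+k\delta^3,$$
and define, on $E\times(0,\infty)$,
$$\Gamma(\theta,\lambda)=\frac1q\sum_{i=1}^k\big(\lambda^{-2/p}|\theta_i|^2+\eta^2\big)^{q/2}-A\log\lambda.$$

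**Lemma 7.** *The Hessian of $\Gamma$ is positive definite. For every point $z=(\theta,\lambda)$ and direction $\xi$,*
$$|\nabla^3\Gamma(z)[\xi,\xi,\xi]|\le51\,(\nabla^2\Gamma(z)[\xi,\xi])^{3/2},\qquad
\nabla^2\Gamma(z)[z,z]\le1+3k\delta^3.$$

*Proof.* For $s>0$, the linear map $(\theta,\lambda)\mapsto(s^{1/p}\theta,s\lambda)$ changes $\Gamma$ by a constant. All three claims are invariant under this map, so we may assume $\lambda=1$. Write $\xi=(h,\ell)$, and set
$$\kappa=\frac2q=1+2\delta\le\frac43,\qquad\beta=1-\frac q2=\frac{2\delta}\kappa\le\frac14.$$

*Step 1: one summand.* Drop the index $i$ and consider
$$G(s)=\tfrac1q\big((1+s\ell)^{-2/p}|\theta+sh|^2+\eta^2\big)^{q/2}.$$
Put $w=h-\ell\theta$ and $\sigma=s/(1+s\ell)$. Then $\theta+sh=(1+s\ell)(\theta+\sigma w)$ and $1-\ell\sigma=(1+s\ell)^{-1}$. Hence $G(s)=(1+s\ell)\,\phi(\sigma)$, where
$$\phi=\tfrac1qW^{q/2},\qquad W(\sigma)=|\theta+\sigma w|^2+\eta^2(1-\ell\sigma)^\kappa.$$
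Differentiating twice gives $G''(s)=(1+s\ell)^{-3}\phi''(\sigma)$. From now on all functions are evaluated at $0$. We have
$$G''=\phi'',\qquad G'''=\phi'''-3\ell\phi''.\tag{9}$$

Since $\kappa(\kappa-1)=\beta\kappa^2$,
$$W=|\theta|^2+\eta^2,\qquad W'=2\langle\theta,w\rangle-\kappa\eta^2\ell,$$
$$W''=2|w|^2+\beta\kappa^2\eta^2\ell^2,\qquad W'''=\beta\kappa^2(2-\kappa)\eta^2\ell^3.$$
The chain rule gives
$$\phi''=\tfrac12W^{-\beta}\Big(W''-\beta\frac{W'^2}W\Big),\qquad
\phi'''=\tfrac12W^{-\beta}\Big(W'''-3\beta\frac{W'W''}W+\beta(1+\beta)\frac{W'^3}{W^2}\Big).$$
Introduce
$$r=W^{-\beta/2}|w|,\qquad\tau=\tfrac\kappa2W^{-\beta/2}\eta|\ell|,\qquad v=\tfrac12W^{-(1+\beta)/2}W'.$$
In these variables,
$$\phi''=r^2+2\beta(\tau^2-v^2),\tag{10}$$
$$\phi'''=2\beta(2-\kappa)\tau^2\ell-2\beta W^{-q/4}\,v\,\big[\,3(r^2+2\beta\tau^2)-2(1+\beta)v^2\,\big].\tag{11}$$

*Step 2: estimates for one summand.* Cauchy–Schwarz, applied to $(\theta,\eta)$ and $(w,-\kappa\eta\ell/2)$, gives $v^2\le r^2+\tau^2$. From $W\ge\eta^2$ and $\eta^{1-\beta}=\eta^{q/2}=\delta$ we get
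$$W^{-q/4}\le\delta^{-1},\qquad\tau\le\tfrac\kappa2\delta|\ell|\le\tfrac23\delta|\ell|,\qquad2\beta\tau^2\le\kappa\delta^3\ell^2.$$
Hence (10) yields
$$\tfrac12r^2\le(1-2\beta)r^2\le\phi''\le r^2+\kappa\delta^3\ell^2.\tag{12}$$

The bracket in (11) is a difference of two numbers in $[0,3(r^2+\tau^2)]$. Also $\kappa(2-\kappa)\le1$ and $\beta\le2\delta$. Therefore
$$\begin{aligned}|\phi'''|&\le\delta^3|\ell|^3+12(r^2+\tau^2)^{3/2}\\
&\le\delta^3|\ell|^3+12\sqrt2\,(r^3+\tau^3)\\
&\le48(\phi'')^{3/2}+7\delta^3|\ell|^3.\end{aligned}\tag{13}$$

*Step 3: summation.* Let
$$H=\nabla^2\Gamma[\xi,\xi]=\sum_i\phi_i''+A\ell^2.$$
By (12), all terms are nonnegative. If $H=0$, then $\ell=0$ and every $w_i=0$, so $\xi=0$. Thus the Hessian is positive definite.

We have $\phi_i''\le H$, $|\ell|\le\sqrt H$ and $k\delta^3\le A$. So (9) and (13) give
$$\begin{aligned}|\nabla^3\Gamma[\xi,\xi,\xi]|&\le\sum_i\Big(48\sqrt{\phi_i''}+3|\ell|\Big)\phi_i''+(7k\delta^3+2A)|\ell|^3\\
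&\le\sqrt H\Big(51\sum_i\phi_i''+9A\ell^2\Big)\le51H^{3/2}.\end{aligned}$$

Finally, for $\xi=z=(\theta,1)$ every $w_i$ vanishes. Then (12) gives $H\le\kappa k\delta^3+A\le1+3k\delta^3$. ∎

*Proof of Proposition 6 for $2<p\le3$.* Define
$$\Phi(x,t)=\Gamma^*(x,-t)=\sup_{\theta,\ \lambda>0}\{\langle\theta,x\rangle-\lambda t-\Gamma(\theta,\lambda)\}.$$

We first find its domain. Let $\Gamma_0(\theta,\lambda)=\frac1q\lambda^{1-q}\sum_i|\theta_i|^q$. Since $u\mapsto u^{q/2}$ is increasing and subadditive,
$$0\le\Gamma+A\log\lambda-\Gamma_0\le k\delta^2/q.$$
Moreover,
$$\sup_\theta\{\langle\theta,x\rangle-\Gamma_0(\theta,\lambda)\}=\frac\lambda p\sum_i|x_i|^p.$$
So $\Phi(x,t)$ is finite exactly when $A\log\lambda-\lambda\big(t-\frac1p\sum_i|x_i|^p\big)$ is bounded above in $\lambda>0$. This happens exactly when $t>\frac1p\sum_i|x_i|^p$.

Since $\Gamma\ge-A\log\lambda$, the function $\Gamma$ tends to $+\infty$ at the boundary of its domain. As $51/\sqrt{676}<2$, Lemma 7 shows that $z\mapsto676\,\Gamma(z/676)$ is self-concordant. Its conjugate is $676\,\Gamma^*$, so $676\,\Phi$ is self-concordant by (F2).

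At a point where $\nabla\Gamma^*=z$, (F2) and Lemma 7 give
$$\big\langle\nabla\Gamma^*,(\nabla^2\Gamma^*)^{-1}\nabla\Gamma^*\big\rangle=\nabla^2\Gamma(z)[z,z]\le1+3k\delta^3.$$
Hence $676\,\Phi$ is a barrier with parameter $676(1+3k\delta^3)$ for $\{(x,t):t\ge\frac1p\sum_i|x_i|^p\}$. Its restriction to $t=1/p$ is the required barrier for $K$. ∎

## 5. Proof of Theorem 1

**The case $p>2$.** The lower bound follows from (1) and $\nu\ge1$.

For the upper bound, let $m=\lfloor D^{1/\delta}\rfloor$. Split the coordinates into
$$k=\lceil n/m\rceil\le1+2nD^{-1/\delta}$$
blocks $x_1,\dots,x_k$, each of size at most $m$. On each block,
$$\|x_i\|_p\le\|x_i\|_2\le m^\delta\|x_i\|_p\le D\|x_i\|_p.$$
So the body $K$ of Section 4 is a $D$-approximation of $B_p^n$. By Proposition 6,
$$\nu_D(p,n)\le676\big(1+3\delta^3+6\delta^3nD^{-1/\delta}\big)\le4056\big(1+\delta^3nD^{-1/\delta}\big).$$

**The case $p<2$.** A body $K$ is a $D$-approximation of $B_p^n$ if and only if $D^{-1}K^\circ$ is a $D$-approximation of $B_q^n$. By (2), $\nu_D(p,n)$ and $\nu_D(q,n)$ agree within a factor $C_0$. The exponents $p$ and $q$ have the same $\delta$, so this case follows from the previous one.

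**The cone.** The cones $\mathcal P_p^n$ and $\mathcal P_q^n$ are dual, so by (F4) we may assume $p>2$. Restricting a barrier to $t=1$ and applying (1) with $D=1$ gives the lower bound. The upper bound follows from the bound for $B_p^n$ and (F4). ∎

## 6. The sharp constant for large $p$

**Lemma 8.** *Let $g$ be self-concordant on $\mathbb R$, and put $y(u)=\frac12(g'(u)-g'(-u))$. For $0<a<b$,*
$$y(b)\ge y(a)+\frac{\min\{y(a),1\}}{a+1}-\frac1{b-a}.$$

*Proof.* Let $d=(g'')^{-1/2}$, and put
$$R=\tfrac12\big(d(a)+d(-a)\big),\qquad u_0=\tfrac12\big(d(-a)-d(a)\big).$$
By (3), for $|u|\le a$,
$$d(u)\ge\max\{d(a)-(a-u),\ d(-a)-(a+u)\}=R-a+|u-u_0|.$$
If $R>a$, this gives $2y(a)=\int_{-a}^ad^{-2}\le2/(R-a)$. So in all cases $R\le a+1/y(a)$, which implies
$$\frac1R\ge\frac{\min\{y(a),1\}}{a+1}.$$

By (3) again, $d(\pm(a+s))\le d(\pm a)+s$ for $s\geq 0$. Convexity of $x\mapsto x^{-2}$ then gives
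$$y(b)-y(a)\ge\int_0^{b-a}\frac{ds}{(R+s)^2}\ge\frac1R-\frac1{b-a}.$$
The last two displays prove the lemma. ∎

*Proof of Theorem 2.* The upper bound is from [6]. For the lower bound, put $\varepsilon=\sqrt{(\log p)/p}$. We may assume $\varepsilon<1/7$. Then $p>3$, so $1/p\le\varepsilon^2$. Set
$$a=1/\varepsilon,\qquad b=a+p\le2p.$$

Let $\Psi$ be the conjugate of a $\nu$-barrier for $B_p^n$. Let $U\in\mathbb R^n$ have independent symmetric coordinates, with $|U_i|=b$ with probability $1/p$ and $|U_i|=a$ otherwise. Let $U^{(i)}$ be $U$ with its $i$th coordinate set to zero. Define
$$g_i(u)=\Psi\big(n^{1/p}(U^{(i)}+ue_i)\big),\qquad y_i(u)=\frac{g_i'(u)-g_i'(-u)}2,\qquad\bar y(u)=\frac1n\sum_i\mathbb Ey_i(u).$$

Take $\theta=n^{1/p}U$ in (5), with $D=1$. Hölder's inequality gives $\|\theta\|_q\ge\|U\|_1$, so
$$\nu\ge\sum_i\big(|U_i|-U_i\,g_i'(U_i)\big).$$
Taking expectations,
$$\frac\nu n\ge\Big(1-\frac1p\Big)a\,(1-\bar y(a))+\frac bp\,(1-\bar y(b)).\tag{14}$$

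By (4), $\frac1n\sum_i|g_i'(U_i)|^p\le1$. As in Lemma 5, this implies
$$\Big(1-\frac1p\Big)\frac1n\sum_i\mathbb Ey_i(a)^p+\frac1p\cdot\frac1n\sum_i\mathbb Ey_i(b)^p\le1.$$
Hence
$$\frac1n\sum_i\mathbb Ey_i(a)^p\le2,\qquad\bar y(b)\le p^{1/p}=e^{\varepsilon^2}\le1+2\varepsilon^2.$$

Bernoulli's inequality gives $\min\{y,1\}\ge y-y^p/p$ for $y\geq 0$. Averaging Lemma 8 therefore yields
$$1+2\varepsilon^2\ \ge\ \frac{a+2}{a+1}\,\bar y(a)-\frac2{p(a+1)}-\frac1p\ \ge\ \frac{a+2}{a+1}\,\bar y(a)-2\varepsilon^2.$$
So $\bar y(a)\le1-\frac1{a+2}+4\varepsilon^2$, and hence $a(1-\bar y(a))\ge1-6\varepsilon$. Now (14) gives
$$\nu/n\ \ge\ (1-\varepsilon^2)(1-6\varepsilon)-4\varepsilon^2\ \ge\ 1-7\varepsilon.\qquad∎$$

## 7. Lifts: proof of Corollary 3

**Lower bounds.** Let $K=P(\mathcal C\cap\mathcal L)$ be a $D$-approximation of $B_p^n$. Here $\mathcal C$ is either the cone of positive semidefinite $r\times r$ matrices or a product of $N$ second-order cones. Put $\nu=r$ in the first case and $\nu=2N$ in the second.

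Replace $\mathcal C$ by its smallest face containing $Q=\mathcal C\cap\mathcal L$. This face is isomorphic to a positive semidefinite cone of size at most $r$, or to a product of at most $N$ second-order cones and rays. Its relative interior meets $\mathcal L$. Restricting the standard logarithmic barrier of the face gives a $\nu$-barrier for $Q$ in its affine hull.

The set $Q$ may be unbounded. Let $Q_R$ be its intersection with a Euclidean ball of radius $R$ centred at a fixed relative interior point. Then $\nu(Q_R)\le\nu+1$ by (F1), so $\nu(P(Q_R))\le\nu+1$ by (F3).

Fix $D'>D$. The body $(D')^{-1}B_p^n$ lies in the interior of $K$, hence in the convex hull of finitely many points of $K$. These points belong to $P(Q_R)$ for large $R$, and then $P(Q_R)$ is a $D'$-approximation. Apply Theorem 1 and let $D'\to D$:
$$2\nu\ \ge\ \nu+1\ \ge\ c\,\big(1+\delta^3nD^{-1/\delta}\big).$$
This proves both lower bounds, for every $p\ne2$.

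**Upper bounds.** For rational $p$, the ball $B_p^k$ has a lift over a product of $O_p(k)$ three-dimensional second-order cones [1, §2]. Each of these is isomorphic to the cone of positive semidefinite $2\times2$ matrices. Taking $k=n$ proves part 1.

For part 2, take the $D$-approximation from Section 5, which has $k\le1+2nD^{-1/\delta}$ blocks. It is described by the $k$ second-order cone constraints $\|x_i\|_2\le z_i$ together with $z\in B_p^k$. This uses $O_p(k)$ cones in total. ∎

**Remark.** We have not optimized the absolute constants. The exact value of $\nu(B_p^n)$ for a given $p\notin\{1,2,\infty\}$ is not determined here.
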